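# Non-Hermitian spectral universality at arbitrary edge points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a large complex random matrix with independent entries and let $A$ be deterministic. We assume neither boundedness, nor normality, nor invertibility of $A$. We prove local universality for $A+X$ at all non-bulk points of the spectrum, provided the local scale is not so small that a single entry of $X$ is visible. The limit is determined by a compact operator, a finite rank operator and six numbers. It describes the eigenvalues, the eigenvector overlaps and their evolution under Brownian noise. The sharp and critical edge classes arise when both operators vanish. In addition there is a continuum of new classes, which occur without fine tuning when $A$ is diagonal with i.i.d. entries.

## 1. Introduction

The limiting density of a Hermitian mean-field random matrix has only three local shapes [AEK], and each carries its own universal statistics. A similar picture has emerged for non-Hermitian matrices $A+X$, where $X$ has independent centered entries of variance $1/N$. Erdős and Ji [EJ] showed that at the boundary of its support the density either jumps (*sharp edge*) or vanishes quadratically (*critical edge*). Universality was proved in the bulk for $A=0$ in [MO], and at sharp edges in [CES, CCEJ]. Cipolloni, Erdős and Ji [CEJ] proved it at critical edges for normal $A$, building on the Gaussian computation of Liu and Zhang [LZ1].

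These edge theorems assume that $A$ and $(A-z)^{-1}$ are bounded at the point $z$ under study. The second assumption is essential, since without it the dichotomy fails already for the density [EJ]. What happens when the spectrum of $A$ approaches $z$ is left open in [CEJ, Remark 2.5]. The closest results treat Gaussian $X$ and finitely many eigenvalues of $A$ located exactly at $z$ [LZ1, LZ2, LZ3].

### 1.1. Main result

We remove the assumptions on $A$. Let $v$ be the solution of the Dyson equation at a point $z$ of the limiting spectrum. In the bulk, the effective number of singular values of $A-z$ below $v$ diverges. We treat the complementary case, in which this number stays bounded.

At such a point we identify the local scale and a set of *edge data*, which always converge along subsequences. Theorem 2.5 states that convergence of the data implies convergence of the rescaled characteristic polynomial, and that the limit depends on nothing else. The only restriction excludes, up to a factor $N^\varepsilon$, a regime where universality is false.

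The theorem has three further consequences.

* The kernel of diagonal and off-diagonal eigenvector overlaps is universal, and so is the multi-time law of the eigenvalues under Brownian noise (Corollary 2.6). For earlier results on diagonal overlaps see [O, Z].
* The limiting intensity has an explicit formula (Theorem 2.7).
* The list bulk, sharp edge, critical edge is incomplete. In the new classes the expected number of points in a disk of radius $R$ grows like $R^s$ with any $s\in(2,3)$, whereas sharp and critical edges have $s=2$ and $s=4$ (Proposition 2.8). Unlike critical edges, these classes persist under perturbations of the model (Corollary 2.9).

A Hermitian transition caused by deformations with power-law density was found in [LS2].

### 1.2. Method and novelties

Following [LS1, CCEJ, CEJ], we move the deformation along a path and control the derivative by Gaussian integration by parts. As in [CCEJ], we expand around the inverse of the deterministic part. In those works the path ends at a solvable model, and the errors are bounded by a local law. Neither tool is available here.

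Instead we compare two arbitrary models, *of different dimensions*, and obtain the limit from the Cauchy criterion. We split the inverse of the deformation into finitely many large singular values, which are kept, and a small part, which is exchanged. This is analogous to the decompositions in [OV, CP]. The change of dimension is absorbed by changing the variance of the noise, through the identity (4.10).

The local law is replaced by the exact formula (3.3) for the mean log-determinant, a Hamilton–Jacobi inequality, and a total positivity argument. The formula is derived from the singular value density in [KO, DF, FL]; for normal $A$, related formulas for the mean density are in [HP, F]. The Hamilton–Jacobi point of view comes from [BGNTW, DHK]. General entries are handled by the interpolation of [KY], with a cutoff on the entrywise $\ell^3$ norm of the resolvent.

Finally, we work with holomorphic families in several variables. Vanishing singular values of $A$ then lie on a removable hypersurface. Convergence of the characteristic polynomial as a holomorphic function was used outside the spectrum in [BCG].

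### 1.3. Notations

We write $\langle T\rangle=N^{-1}\operatorname{Tr}T$ and $|T|^2=T^*T$. The operator and Schatten norms are $\|T\|$ and $\|T\|_p$, while $\|\cdot\|_{L^p}$ refers to random variables. The $\mathcal E_j$ are independent standard exponential variables. Holomorphic functions converge locally uniformly, and point processes converge vaguely.

The regularized determinant $\det_5(1-T)=\det(1-T)\exp(\sum_{l\le4}\operatorname{Tr}T^l/l)$ is continuous in $\|\cdot\|_5$ and vanishes exactly when $1-T$ is not invertible [S, Ch. 9]. We often use the following fact.

**(T)** Operators that converge in norm and are bounded in $\|\cdot\|_4$ converge in $\|\cdot\|_5$. Hence the trace of a product of norm convergent factors converges if five of them are bounded in $\|\cdot\|_4$, or if one has bounded rank.

## 2. Main result

**Definition 2.1.** An $N\times N$ matrix $X$ is an *IID matrix* if its entries are independent, $\mathbb EX_{ab}=\mathbb EX_{ab}^2=0$, $\mathbb E|X_{ab}|^2=1/N$, and each moment of $\sqrt N X_{ab}$ is bounded uniformly in $N,a,b$. It is a *Ginibre matrix* if the entries are Gaussian.

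By shifting $A$ we place the base point at the origin.

**Definition 2.2.** The origin is an *edge point* of $A+X$ at level $q=q_N>0$ if $A=\sqrt q\,(B_N^{-1}+K_N)$ and, for some constants $\mathfrak C,\varepsilon>0$,
$$\|B_N\|_4\le\mathfrak C,\qquad|\operatorname{Tr}B_NB_N^*-Nq|\le\mathfrak C,\qquad\|K_N\|+\operatorname{rank}K_N\le\mathfrak C,\qquad Nq\ge N^\varepsilon.\tag{2.1}$$

The limiting spectrum is the closure of $\{z:\langle|A-z|^{-2}\rangle>1\}$ [Zh]. The next lemma, proved in Appendix A, shows that the first three conditions hold at each of its non-bulk points. Put $\mathfrak n(q)=\operatorname{Tr}q^2(|A|^2+q)^{-2}$. In the regular bulk, $\mathfrak n(v^2)$ is of order $N$.

**Lemma 2.3.** *Suppose that $\langle|A|^{-2}\rangle\in[1,\infty]$, and let $v\ge0$ solve $\langle(|A|^2+v^2)^{-1}\rangle=1$. If $\mathfrak n(v^2)$ stays bounded, then the first three conditions in (2.1) hold with $q=\min\{q'\ge v^2:\mathfrak n(q')\ge1/4\}$. Moreover, the domain $\Omega$ defined in (2.2) then contains the origin.*

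The last condition in (2.1) cannot be replaced by $Nq\ge1$. For $A=\operatorname{diag}(0,N,\dots,N)$ and $q=1/N$, the smallest eigenvalue of $A+X$ is $X_{11}+o(N^{-1/2})$ with high probability, and this is not universal.

**Definition 2.4.** At an edge point set
$$\delta=\frac1{Nq},\qquad\gamma_N=\frac1{\max\{1,|\operatorname{Tr}B_N^2B_N^*|\}},\qquad r=\gamma_N\sqrt q.$$
The *edge data converge* to $\mathfrak d=(B,K,\gamma,\kappa_0,g,\chi,\nu,\sigma)$ if there are isometries $U_N:\mathbb C^N\to\ell^2$ such that $U_NB_NU_N^*\to B$ and $U_NK_NU_N^*\to K$ in norm, and
$$\gamma_N\to\gamma,\qquad\operatorname{Tr}B_NB_N^*-Nq\to\kappa_0,\qquad\gamma_N\operatorname{Tr}B_N^2B_N^*\to g,$$
$$\operatorname{Tr}B_N^3B_N^*\to\chi,\qquad\operatorname{Tr}B_N^2(B_N^*)^2\to\nu,\qquad\|B_N\|_4^4\to\sigma+\|B\|_4^4.$$

*The data always converge along a subsequence.* Indeed, the scalars are bounded. For the operators, use an eigenbasis of $|B_N|^2+|B_N^*|^2+|K_N|^2+|K_N^*|^2$ ordered by decreasing eigenvalues. The rows and columns beyond the first $M$ then have norm $O(M^{-1/4})$.

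If $\sigma=0$ and $\|B\|_2<\infty$, put $\omega(w)=\kappa_0-\|B\|_2^2+2\operatorname{Re}[(g-\gamma\operatorname{Tr}B^2B^*)w]$. In all other cases put $\omega\equiv-\infty$. Define
$$\Omega_m=\{(w,\zeta)\in\mathbb C\times\mathbb C^m:\omega(w)+|\zeta|^2<0\},\qquad\Omega=\Omega_0.\tag{2.2}$$
If $\Omega$ is not empty, it is the plane or a half-plane.

### 2.1. Main result

Let $Y_1,\dots,Y_m$ be independent Ginibre matrices, independent of $X$. We study
$$\mathsf P_N(w,\zeta)=\det\Big(A+X+\sqrt\delta\sum_{j=1}^m\zeta_jY_j-rw\Big)\exp\Big(\sum_{l=1}^4\frac{(\gamma_Nw)^l}l\operatorname{Tr}B_N^l\Big).$$

**Theorem 2.5.** *Let $X$ be an IID matrix, let the origin be an edge point of $A+X$, and suppose that the edge data converge to $\mathfrak d$. Fix $m\ge0$ and $w_0\in\Omega$ such that $1-\gamma w_0B$ is invertible. Then $\Xi_N=\mathsf P_N/\mathsf P_N(w_0,0)$ converges in law to a random holomorphic function $\Xi$ on $\Omega_m$.*

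*The law of $\Xi$ depends on $A$ only through $\mathfrak d$, and does not depend on the distribution of $X$. For each fixed $\zeta$ whose slice of $\Omega_m$ is nonempty, $\Xi(\cdot,\zeta)$ is almost surely not identically zero.*

**Corollary 2.6.** *Under the same assumptions the following limits exist in law, jointly, and depend only on $\mathfrak d$ (and on the normalization point $w_0$).*

1. *The eigenvalues of $(A+X)/r$ converge on $\Omega$ to the zero process $\Pi_{\mathfrak d}$ of $\Xi(\cdot,0)$.*
2. *Let $Y(s)$ be an independent matrix Brownian motion with $Y(1)$ Ginibre, and let $0\le\tau_1<\dots<\tau_m$. The eigenvalues of $(A+X+Y(\delta\tau_j))/r$ converge on $\{\omega+\tau_j<0\}$, for all $j$ simultaneously.*
3. *Let $\mathcal O_N(w,w')=\delta\langle(A+X-rw)^{-1}((A+X-rw')^{-1})^*\rangle$. Then $H_N(w,w')=\Xi_N(w,0)\overline{\Xi_N(w',0)}\,\mathcal O_N(w,w')$ converges locally uniformly on $\Omega^2$.*

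If $A+X$ has simple eigenvalues with spectral projections $P_i$, the double residues of $\mathcal O_N$ are the rescaled overlaps $(\delta/\gamma_N)^2\operatorname{Tr}P_iP_j^*$.

For the next statement, let $b_j(w)$ be the singular values of $B(1-\gamma wB)^{-1}$ and put
$$\kappa(w)=\lim_{N\to\infty}\big(\|B_N(1-\gamma_NwB_N)^{-1}\|_2^2-Nq\big).$$
This limit exists and is a function of $\mathfrak d$, by (6.1). With an independent standard real Gaussian $\mathcal N$, define
$$S_{w,u}=\kappa(w)-\sigma u+\sqrt\sigma\,\mathcal N+\sum_j\Big(\frac{b_j(w)^2\,\mathcal E_j}{1+ub_j(w)^2}-b_j(w)^2\Big),\qquad\mathfrak f(w)=\int_0^\infty\mathbb E(S_{w,u})_+\,du.\tag{2.3}$$

**Theorem 2.7.** *If $K_N=0$, the intensity of $\Pi_{\mathfrak d}$ on $\Omega$ is $\frac1{4\pi}\Delta\big(\mathfrak f(w)+\log|\det_5(1-\gamma wB)|^2\big)$.*

We do not treat real matrices or the bulk. Convergence holds in law, and we make no claim about higher correlation functions. We also do not claim that distinct data always give distinct laws.

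### 2.2. Examples and extensions

**Regular edges.** Suppose that $\langle|A|^{-2}\rangle=1$ and $\|A^{-1}\|\le N^{1/2-\varepsilon}$. Then (2.1) holds with $K_N=0$ and $q=\|A^{-1}\|_4^{-2}$. The operator $B$ vanishes exactly when
$$\|A^{-1}\|^4=o(\operatorname{Tr}|A|^{-4}),$$
and in particular when $\|A^{-1}\|=o(N^{1/4})$. In that case $\sigma=1$ and
$$\kappa(w)=\kappa_0+2\operatorname{Re}(gw)+\gamma^2\big(\nu|w|^2+2\operatorname{Re}(\chi w^2)\big).\tag{2.4}$$

If $\gamma=0$, the data agree up to a rotation with those of $A=1$, so we obtain the Ginibre edge. If $g=0$ and $\gamma\nu>0$, we obtain a critical edge with shape parameter $(\nu-2|\chi|)/(\nu+2|\chi|)$. Thus the result of [CEJ] holds, as convergence in law, without normality and under the weaker condition above. The higher order singularities of [AK] all have shape parameter zero, and they all give the same process on this scale.

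**New classes.** The following two statements are proved in Appendix A.

**Proposition 2.8.** *Let $K_N=0$, and let $n(R)$ be the expected number of points of $\Pi_{\mathfrak d}$ in $\{|w|\le R\}$.*

1. *If $B=0$ and $\sigma>0$, then $n\equiv0$, or $n(R)\asymp R^2$, or $n(R)\asymp R^4$ as $R\to\infty$.*
2. *Suppose that $\sigma=0$, $\gamma>0$, $g=\gamma\operatorname{Tr}B^2B^*$ and $B=\operatorname{diag}(1/\alpha_j)$, where $\#\{j:|\alpha_j|\le R\}\asymp R^s$ for some $s\in(2,3)$. Then $\Omega=\mathbb C$ and $n(R)\asymp R^s$.*

Hence the processes in (2) differ from the regular ones, and from each other for distinct $s$, even after affine changes of coordinates.

**Corollary 2.9.** *Let $0<p<1$ and $c>0$. Let $A$ be diagonal and independent of $X$, with i.i.d. entries whose density $\mu$ satisfies*
$$\mu(a)=c(\operatorname{Re}a)_+^p+o(|a|^p)\quad(a\to0),\qquad\int|a|^{-2}\mu(a)\,d^2a=1.$$
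*Then the eigenvalues of $N^{1/(p+2)}(A+X)$ converge in law to a universal point process. Conditionally on a Poisson process $(\alpha_j)$ of intensity $c(\operatorname{Re}\alpha)_+^p$, the limit is a dilation of the process in Proposition 2.8(2), with $s=p+2$.*

Such points need no tuning. Let $\mu$ be a smooth positive multiple of $\operatorname{dist}(\cdot,\partial\mathcal D)^p$ on a smooth bounded domain $\mathcal D$. Then $z\mapsto\int|a-z|^{-2}\mu(a)\,d^2a$ is continuous on $\partial\mathcal D$. If it takes values on both sides of $1$ along a boundary curve, which is an open condition, the corollary applies at some point of that curve. In contrast, critical edges occur for at most countably many values of the variance [EJ].

## 3. Universality for holomorphic families

In Sections 3–5 the noise $X$ is $\sqrt{nt}$ times an $n\times n$ IID matrix. Its entries thus have variance $t\le1$. We write $\lambda=1/t$ and $\Phi(B)=\log|\det(1+XB)|^2$.

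**Definition 3.1.** For $L\ge1$, the pair $(B,t)$ is *$L$-admissible* if
$$\|B\|_4\le L,\qquad|\operatorname{Tr}|B|^2-\lambda|\le L,\qquad\operatorname{Tr}\frac{|B|^2}{1+L|B|^2}-\lambda\le-\frac1L.$$

We will check the last condition with the identity
$$\operatorname{Tr}\frac{|B|^2}{1+L|B|^2}-\lambda=(\operatorname{Tr}|B|^2-\lambda)-L\operatorname{Tr}|B|^4+L^2\operatorname{Tr}\frac{|B|^6}{1+L|B|^2}.\tag{3.1}$$
In particular, small changes of the three terms on the right preserve admissibility, with $2L$ in place of $L$.

The following is our main technical result.

**Theorem 3.2.** *Let $U\subset\mathbb C^d$ be open and connected, $x_0\in U$, $n=n_N\to\infty$ and $t=t_N\le n^{-\varepsilon}$. Let $B_N(x)$ be $n\times n$ matrices, holomorphic near each compact subset of $U$ for large $N$. Suppose that, locally uniformly and for some isometries $U_N,V_N:\mathbb C^n\to\ell^2$,*
$$\begin{gathered}\|U_NB_N(x)V_N^*-B(x)\|\to0,\qquad\|B_N(x)\|_4^4\to\sigma+\|B(x)\|_4^4,\\ \operatorname{Tr}B_N(x)B_N(x')^*-\lambda\to\kappa(x,x').\end{gathered}\tag{3.2}$$
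*Suppose also that $\sigma>0$, or that $\kappa(x,x)<\|B(x)\|_2^2\le\infty$ for all $x$.*

*Then $f_N(x)=\det(1+XB_N(x))$, divided by $f_N(x_0)$, converges in law to a random holomorphic function. Its law depends only on $(B(\cdot),\sigma,\kappa)$ and $x_0$.*

Under these assumptions $(B_N(x),t)$ is admissible for large $N$, with $L$ uniform on compact sets. Indeed, by (T), the expression (3.1) converges locally uniformly to
$$\kappa(x,x)-L\sigma-L\operatorname{Tr}|B(x)|^4(1+L|B(x)|^2)^{-1}.$$
This is continuous in $x$ and decreases to a negative limit as $L\to\infty$.

The proof of the theorem rests on three propositions, proved in Sections 4.1, 5 and 4.3 respectively. Constants may depend on $L$ and on the number of matrices involved, but never on $n$ or $t$.

**Proposition 3.3.** *If $X$ is Gaussian and $B$ has singular values $b_j$, then*
$$\mathbb E\Phi(B)=\int_0^\infty\mathbb E\Big(\sum_j\frac{b_j^2\mathcal E_j}{1+ub_j^2}-\lambda\Big)_+du.\tag{3.3}$$
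*If $(B,t)$ is $L$-admissible, this is at most $C$. Moreover, $\mathbb E|\det(1+XB)|^2\le C\lambda$ for any law of $X$.*

Call $F:\mathbb R^k\to\mathbb R$ *shift invariant* if it depends only on differences of its arguments.

**Proposition 3.4.** *In the setting of Theorem 3.2, let $X$ be Gaussian and write $\Phi(x)=\Phi(B_N(x))$.*

1. *The variables $\Phi(x)-\Phi(x_0)$ are uniformly integrable for large $N$ and $x$ in a compact set.*
2. *If $F$ is smooth and shift invariant with bounded derivatives, then $\mathbb EF(\Phi(x_1),\dots,\Phi(x_k))$ has a limit that depends only on $(B(\cdot),\sigma,\kappa)$.*

**Proposition 3.5.** *Let $(B_i,t)$, $i\le k$, be $L$-admissible, with $t\le n^{-\varepsilon}$. Replacing $X$ by a Gaussian matrix changes $\mathbb EF(\Phi(B_1),\dots,\Phi(B_k))$ by $O(\|F\|_{C^3}t^{1/16})$. The probability that one of the determinants vanishes is $O(t^{1/16})$.*

*Proof of Theorem 3.2.* By Propositions 3.4 and 3.5, the finite dimensional distributions of $\Phi(x)-\Phi(x_0)$ converge to a universal limit. A holomorphic function on $U$ that equals $1$ at $x_0$ is determined by its modulus. It therefore suffices to prove tightness.

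Fix a compact set $\mathcal K\subset U$ and put $\ell=\log^2\lambda$. Let $\mathcal G$ be the event that $\sup_{\mathcal K}\Phi\le\ell$ and $\Phi(x_0)\ge-\ell$. We claim that $\mathbb P(\mathcal G)\to1$. The upper bound follows from $\mathbb E|f_N|^2\le C\lambda$ and the mean value inequality. For Gaussian $X$, we have $\mathbb E\Phi(x_0)\ge0$ and $\mathbb E\Phi(x_0)_+\le\log(1+C\lambda)$, so $\mathbb P(\Phi(x_0)\le-\ell/2)\to0$. Proposition 3.5 transfers the lower bound to general $X$.

Choose $h$ with $\|h\|_{C^3}\le C\ell$ and $\min\{y_+,2\ell\}\le h(y)\le1+|y|$. By Propositions 3.5 and 3.4(1), for $x\in\mathcal K$,
$$\mathbb E\big[\mathbf 1_{\mathcal G}(\Phi(x)-\Phi(x_0))_+\big]\le\mathbb Eh(\Phi(x)-\Phi(x_0))\le C+C\ell t^{1/16}\le C'.$$
Since $\Phi$ is subharmonic, $\sup|f_N/f_N(x_0)|$ is tight on compact subsets of the interior of $\mathcal K$. Montel's theorem completes the proof. ∎

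## 4. Evolution of the log-determinant

The matrix $X$ is Gaussian until Section 4.3. For $\eta>0$ define
$$\mathbf B=\begin{pmatrix}0&-B^*\\B&0\end{pmatrix},\quad W=\begin{pmatrix}0&X\\-X^*&0\end{pmatrix},\quad V=\eta+W,\quad G=(1+\mathbf BV)^{-1}\mathbf B,\quad\Phi_\eta(B)=\log\det(1+\mathbf BV).$$
These are continuous in $B$. When proving estimates we may therefore assume that $B$ is invertible with distinct singular values. With $D=B^{-1}+X$ and $Q=D^*(DD^*+\eta^2)^{-1}$,
$$G=\begin{pmatrix}\eta(DD^*+\eta^2)^{-1}&-Q^*\\Q&\eta(D^*D+\eta^2)^{-1}\end{pmatrix},\qquad\Phi_\eta=\log\det(D^*D+\eta^2)+\log|\det B|^2.$$

Let $E_1,E_2$ be the two block projections, $P$ the block diagonal part of $G$, and $m=\operatorname{Tr}E_1G=\operatorname{Tr}E_2G$. Then
$$G^*G=GG^*=P/\eta,\qquad\|G\|\le1/\eta,\qquad G=\mathbf B-\mathbf BVG,\qquad\partial_\eta\Phi_\eta=2m.\tag{4.1}$$

The derivatives of $G$ and $\Phi_\eta$ in the direction of an independent copy $\widetilde W$ of $W$ are $-G\widetilde WG$ and $\operatorname{Tr}G\widetilde W$. Gaussian integration by parts uses
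$$\begin{aligned}\widetilde{\mathbb E}\,\widetilde WT\widetilde W&=-t\big(\operatorname{Tr}(E_2T)E_1+\operatorname{Tr}(E_1T)E_2\big),\\ \widetilde{\mathbb E}\,\widetilde W\operatorname{Tr}(\widetilde WT)&=-t(E_1TE_2+E_2TE_1).\end{aligned}\tag{4.2}$$
For several matrices $B_i$ and $F=F(\Phi_\eta(B_1),\dots,\Phi_\eta(B_k))$, with partial derivatives $F_i$ and $F_{ij}$, this gives at fixed $\eta$
$$\partial_t\mathbb EF=\mathbb E\Big[\sum_iF_im_i^2+\sum_{i,j}F_{ij}\operatorname{Re}\operatorname{Tr}Q_iQ_j^*\Big].\tag{4.3}$$

In particular $\partial_t\mathbb E\Phi_\eta=\mathbb Em^2$. Along the segment $(t+u,\eta(1-u/s))$, $0\le u\le s$, the derivative of the mean regularized log-determinant is thus $\mathbb Em^2-2(\eta/s)\mathbb Em\ge-\eta^2/s^2$. Hence, for $t\ge0$ and $s>0$,
$$\mathbb E\Phi\big|_{t+s}\ge\mathbb E\Phi_\eta\big|_t-\eta^2/s.\tag{4.4}$$

### 4.1. A single matrix

Put $a_j=b_j^{-2}$. The eigenvalues $x_j$ of $D^*D$ have the joint density
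$$\frac1{n!}\prod_{i<j}\frac{x_j-x_i}{a_j-a_i}\ \det[w_i(x_j)],\qquad w_i(x)=\lambda e^{-\lambda(a_i+x)}I_0(2\lambda\sqrt{a_ix});\tag{4.5}$$
see [KO], [DF, Prop. 5] or [FL, §2.1]. The one-point function is $\rho_1=\sum_ip_iw_i$, where the polynomials $p_i$ have degree less than $n$ and satisfy $\int p_iw_l=\delta_{il}$.

*Proof of Proposition 3.3.* We have $m=\sum_j\eta/(x_j+\eta^2)$. As $\eta\to0$, the diagonal terms of $\mathbb Em^2$ tend to $\rho_1(0)$, and the others are $O(\eta^2\log^2\eta)$. This is locally uniform in $t>0$, so $\partial_t\mathbb E\Phi=\rho_1(0)$.

For a polynomial $p$ we have $\int pw_i=(e^{t\mathcal L}p)(a_i)$, where $\mathcal L=x\partial_x^2+\partial_x$. Hence $p_i=e^{-t\mathcal L}\ell_i$, where $\ell_i$ are the Lagrange polynomials for the nodes $a_l$. Since $(e^{-t\mathcal L}x^k)(0)=k!(-t)^k$,
$$p_i(0)=\lambda\int_0^\infty\ell_i(-u)e^{-\lambda u}\,du.$$
Put $\mathcal P(u)=\prod_j(1+ub_j^2)$, so that $\ell_i(-u)=\mathcal P(u)/((u+a_i)\mathcal P'(-a_i))$. We obtain
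$$-\partial_\lambda\mathbb E\Phi=\sum_i\int_0^\infty\frac{e^{-\lambda(u+a_i)}\mathcal P(u)}{(u+a_i)\mathcal P'(-a_i)}\,du,\qquad\partial_\lambda^2\mathbb E\Phi=\Big(\sum_i\frac{e^{-\lambda a_i}}{\mathcal P'(-a_i)}\Big)\int_0^\infty e^{-\lambda u}\mathcal P(u)\,du.$$

The sum in parentheses is the density at $\lambda$ of $S=\sum_jb_j^2\mathcal E_j$, because $\mathbb Ee^{-uS}=1/\mathcal P(u)$. Both $\mathbb E\Phi$ and its derivative vanish as $\lambda\to\infty$. Therefore
$$\mathbb E\Phi=\int_0^\infty\mathcal P(u)\,\mathbb E[(S-\lambda)_+e^{-uS}]\,du.$$
Under the tilted law $\mathcal P(u)e^{-uS}d\mathbb P$, the variable $S$ is distributed as $S_u=\sum_jb_j^2\mathcal E_j/(1+ub_j^2)$. This proves (3.3).

The function $\psi(u)=\log\mathcal P(u)-\lambda u$ is concave. Admissibility gives $\psi'(0)\le L$ and $\psi'(L)\le-1/L$, so $\psi(u)\le C-u/L$. Since $\mathbb Ee^{u(S_u-\lambda)}=e^{\psi(u)}$,
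$$\mathbb E(S_u-\lambda)_+\le\min\{L+L^2,\ e^{\psi(u)}/u\},\qquad-\partial_\lambda\mathbb E\Phi=\int_0^\infty\mathbb P(S_u>\lambda)\,du\le\int_0^\infty e^{\psi(u)}du.\tag{4.6}$$
The first bound gives $\mathbb E\Phi\le C$.

Finally, for any law of $X$, distinct minors of $X$ are orthogonal, and those of size $k$ have second moment $k!\,t^k$. By the Cauchy–Binet formula, $\mathbb E|\det(1+XB)|^2=\lambda\int_0^\infty e^{\psi(u)}du\le C\lambda$. ∎

From now on $\eta=\xi t$ with $\xi\in(0,1]$. We write $R=B(1+XB)^{-1}=D^{-1}$.

**Lemma 4.1.** *If $(B,t)$ is $L$-admissible, then, with $C$ independent of $\xi$,*
$$\mathbb E|\Phi_\eta-\Phi|\le C\xi,\qquad\mathbb P(\|R\|\ge1/\eta)\le C\xi,\qquad\mathbb E2^{\eta m}\le C.$$

*Proof.* Put $\theta=\xi/(2L)$ and $s=(\lambda-\theta)^{-1}-t\ge\theta t^2$. By (4.4) and the second bound in (4.6),
$$\mathbb E(\Phi_\eta-\Phi)\le\theta\int_0^\infty e^{\psi(u)+\theta u}du+\xi^2/\theta\le C\xi.$$
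Let $\varphi(x)=\eta^2/(x+\eta^2)$. Then $\eta m=\sum_j\varphi(x_j)\le\Phi_\eta-\Phi$, and the first two claims follow.

We next show that the polynomial $\mathcal Q(z)=\mathbb E\prod_j(1+z\varphi(x_j))$ has only real zeros. Suppose that $\mathcal Q(z)=0$ with $z\notin\mathbb R$. By (4.5) and Andréief's identity, there is a nonzero complex polynomial $p$ of degree at most $n-1$ such that $h=p\,(1+z\varphi)$ is orthogonal to all $w_i$.

The kernel $I_0(2\sqrt{ax})=\sum_k(ax)^k/k!^2$ is strictly totally positive. Consequently, a nonzero continuous real function orthogonal to all $w_i$ changes sign at least $n$ times [K]. This applies to $\operatorname{Re}(e^{i\vartheta}h)$ for almost every $\vartheta$.

On the other hand, average the number of sign changes over $\vartheta\in[0,\pi)$. Each real zero of $p$ contributes at most one. The other factors of $h$ contribute at most $\pi^{-1}$ times the total variation of their arguments. This variation is less than $\pi$ for each linear factor, and also for $1+z\varphi$, because $\varphi$ is monotone. The average is thus less than $n$, a contradiction.

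Since the coefficients of $\mathcal Q$ are nonnegative, $\mathcal Q(z)=\prod_l(1+\mu_lz)$ with $\mu_l\ge0$. Hence $\mathbb E2^{\eta m}\le\mathcal Q(1)\le e^{\mathcal Q'(0)}=e^{\mathbb E\eta m}\le C$. ∎

In the next two lemmas, constants may also depend on $\xi$ and on the moment $p$.

**Lemma 4.2.** *Let $(B,t)$ be $L$-admissible. For all deterministic vectors $u$ and all $p<\infty$,*
$$\|u^*Pu\|_{L^p}\le C|\mathbf Bu|^2.\tag{4.7}$$
*If moreover $u=E_2u$ and $v=E_1v$, then $\|u^*(G-\mathbf B)v\|_{L^4}\le C|\mathbf Bu||\mathbf Bv|$.*

*Proof.* For (4.7) it suffices, by symmetry, to take $u$ in the first block. Put $y=Bu$, so that $u=Dy-Xy$. Let $D'=D(1-yy^*/|y|^2)$. This matrix is independent of $Xy$, and $D'D'^*\le DD^*$. Thus
$$u^*Pu\le2\eta|y|^2+2(Xy)^*\eta(D'D'^*+\eta^2)^{-1}Xy.$$
Given $D'$, the last term has $L^p$ norm at most $Ct|y|^2\operatorname{Tr}\eta(D'D'^*+\eta^2)^{-1}$. By interlacing, this trace is at most $m+1/\eta$. Lemma 4.1 now gives (4.7).

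For the second claim, let $Z=u^*(G-\mathbf B)v$ and $\varrho=|\mathbf Bu||\mathbf Bv|$. Let $M<\infty$ be the supremum of $\|Z\|_{L^4}/\varrho$ over all such $u,v$. With $y=\mathbf Bu=E_1y$, (4.1) gives $Z=y^*VGv$. By (4.2),
$$\mathbb E|Z|^4=\mathbb E\Big[(\eta+tm)(y^*Gv)Z\bar Z^2+t(y^*Gv)(u^*GE_2Gv)\bar Z^2-2t(y^*G^*u)(v^*G^*E_2Gv)|Z|^2\Big].$$

Here $y^*Gv=y^*Pv$. By (4.1) and (4.7), both $y^*Gv$ and $t\,u^*GE_2Gv$ are $O(\varrho)$ in every $L^p$. Likewise $t\,v^*G^*E_2Gv=O(|\mathbf Bv|^2)$. Finally, $\|y^*G^*u\|_{L^4}\le(1+LM)|y|^2$. Hölder's inequality yields
$$\|Z\|_{L^4}^2\le C\varrho\|Z\|_{L^4}+C(1+M)\varrho^2.$$
Hence $M^2\le C(1+M)$, and $M$ is bounded. ∎

### 4.2. Derivatives in the deformation

Fix $\xi$. Let $F$ be smooth and shift invariant, with derivatives of polynomial growth. Set
$$\mathcal F=\mathbb EF(\Phi_{\xi t}(B_1),\dots,\Phi_{\xi t}(B_k)),\qquad[F]=\max_{1\le|\alpha|\le6}\|\partial^\alpha F(\Phi_{\xi t}(B_1),\dots,\Phi_{\xi t}(B_k))\|_{L^2}.$$
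The quantity $\mathcal F$ is unchanged if all $B_i$ are padded with zeros, or replaced by $UB_iV$ with common unitaries $U,V$. It is therefore defined for finite rank operators on any Hilbert space.

Let $\partial_\Delta$ denote the derivative along $B_i+\tau\Delta_i$ at $\tau=0$, and define $\boldsymbol\Delta_i$ in the same way as $\mathbf B_i$.

**Lemma 4.3.** *Let all $(B_i,t)$ be $L$-admissible. There are numbers $c_{ij},c_{ijlh}=O([F])$, independent of $\Delta$, such that*
$$\partial_\Delta\mathcal F=\operatorname{Re}\sum c_{ij}\operatorname{Tr}\Delta_iB_j^*+O\big([F]\max\|\Delta_i\|_4\big),\tag{4.8}$$
$$\partial_\Delta\mathcal F=\operatorname{Re}\sum c_{ij}\operatorname{Tr}\Delta_iB_j^*+\operatorname{Re}\sum c_{ijlh}\operatorname{Tr}\Delta_iB_j^*B_lB_h^*+O\big([F]\max\|\boldsymbol\Delta_i\mathbf B_j\mathbf B_l\mathbf B_h\|_2\big).\tag{4.9}$$
*Moreover, if $\eta=\xi t$ varies with $t$,*
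$$\operatorname{Re}\sum c_{ij}=2t^2\frac{d\mathcal F}{dt}.\tag{4.10}$$

*Proof.* **Step 1: chains.** A *chain* of length $\ell\ge1$ is a product
$$\Gamma=t^{\ell-1}E_{a_0}G_{i_1}E_{a_1}\cdots G_{i_\ell}E_{a_\ell}.$$
A *coefficient* $S$ is a derivative of $F$ of positive order, multiplied by nonnegative powers of $t$ and $\eta$ and by factors $t\operatorname{Tr}\Gamma$.

We have $\|G_i\|_2^2=2m_i/\eta$ and $t/\eta=1/\xi$. Hence $|t\operatorname{Tr}\Gamma|\le C\max_i\eta m_i$. By Lemma 4.1, these factors have bounded moments of all orders.

If $u$ and $v$ lie in the same block, then
$$|v^*\Gamma u|\le C(v^*P_{i_1}v)^{1/2}(u^*P_{i_\ell}u)^{1/2}.$$
For $\ell=1$ this holds because only a diagonal block of $G$ contributes. For $\ell\ge2$ it follows from (4.1). Now let $T=\sum_js_ju_jv_j^*$ be a blockwise singular value decomposition of a deterministic block diagonal matrix. By (4.7),
$$\|\operatorname{Tr}T\Gamma\|_{L^p}\le C\sum_js_j|\mathbf B_{i_1}v_j||\mathbf B_{i_\ell}u_j|\le C\|T\|_2\|\mathbf B_{i_1}\|_4\|\mathbf B_{i_\ell}\|_4\le C\|T\|_2.\tag{4.11}$$

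**Step 2: integration by parts.** Each of $\mathbb E[S\,V\Gamma]$ and $\mathbb E[S\,\Gamma V]$ is a finite linear combination of terms $\mathbb E[S'\Gamma']$. The combination depends only on the formal structure of $S$ and $\Gamma$.

To see this, apply (4.2). A derivative falling on $\Gamma$ splits it into a factor $t\operatorname{Tr}\Gamma_1$ and a chain. A derivative falling on a factor $t\operatorname{Tr}\Gamma_2$ attaches that factor, lengthened by one resolvent, to $\Gamma$. A derivative falling on $F$ attaches $tG_j$ to $\Gamma$. In each case the powers of $t$ are those in the definitions of Step 1.

**Step 3: expansion.** We have
$$\partial_\Delta\mathcal F=\sum_i\mathbb E\big[F_i\operatorname{Tr}\boldsymbol\Delta_i(V-VG_iV)\big].$$
Integrate each $V$ by parts. Block diagonal multiples of the identity have zero trace against $\boldsymbol\Delta_i$. What remains is a combination of terms $\mathbb E[S\operatorname{Tr}\boldsymbol\Delta_i\Gamma]$.

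Substitute $G_j=\mathbf B_j-\mathbf B_jVG_j$ for the first resolvent of $\Gamma$, and use Step 2. We obtain terms of the two types
$$\mathbb E[S']\operatorname{Tr}\boldsymbol\Delta_iE_a\mathbf B_jE_b,\qquad\mathbb E[S'\operatorname{Tr}\boldsymbol\Delta_iE_a\mathbf B_j\Gamma'].$$
Those of the first type are multiples of $\operatorname{Tr}\Delta_iB_j^*$ or of its conjugate. They define the $c_{ij}$. In those of the second type, $\boldsymbol\Delta_iE_a\mathbf B_j$ is block diagonal, so (4.11) proves (4.8).

Now expand the terms of the second type twice more. Deterministic traces of three off-diagonal factors vanish. Those with four factors define the $c_{ijlh}$, and (4.11) bounds the remainder. This proves (4.9). There were at most five integrations by parts, so only derivatives of $F$ up to order six occur.

**Step 4: proof of (4.10).** Let $\mathcal F(\epsilon)$ correspond to the matrices $B_i\oplus\epsilon$ of size $n+1$. The $c_{ij}$ are expectations of coefficients, so they are continuous in $\epsilon$ and unaffected by zero padding. By (4.9),
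$$\mathcal F(\epsilon)=\mathcal F+\tfrac12\epsilon^2\operatorname{Re}\sum c_{ij}+o(\epsilon^2).$$

We compute the same expansion directly. Let $x$, $y^*$ and $x_*$ be the new column, row and corner entry of $X$. Put $h_i=x_*-y^*Q_ix$. By the Schur complement formula, $\Phi_\eta(B_i\oplus\epsilon)-\Phi_\eta(B_i)$ equals
$$\log\Big(|1+\epsilon h_i|^2+\epsilon^2\big(\eta+x^*(G_i)_{11}x\big)\big(\eta+y^*(G_i)_{22}y\big)\Big).$$
Given the old entries, $\mathbb Eh_i=\mathbb Eh_ih_j=0$ and $\mathbb Eh_i\bar h_j=t+t^2\operatorname{Tr}Q_iQ_j^*$. The new entries have Gaussian tails, so we may expand under the expectation. The coefficient of $\epsilon^2$ is
$$\mathbb E\Big[\sum_iF_i(\eta+tm_i)^2+\sum_{i,j}F_{ij}\big(t+t^2\operatorname{Re}\operatorname{Tr}Q_iQ_j^*\big)\Big].$$
Shift invariance gives $\sum_iF_i=\sum_{i,j}F_{ij}=0$. By (4.3) and $\partial_\eta\Phi_\eta=2m$, the coefficient therefore equals $t^2(\partial_t+\xi\partial_\eta)\mathbb EF=t^2\,d\mathcal F/dt$. ∎

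### 4.3. Replacing the entries

*Proof of Proposition 3.5.* Put $\mathcal T_i=\sum_{a,b}|(R_i)_{ab}|^3$ and $\Lambda=\lambda^{5/4}$.

**The Gaussian bound.** Take $\eta=t$. The singular value decomposition of $D$ gives
$$|R_{ab}-Q_{ab}|\le t\|R\|\big((G_{22})_{aa}(G_{11})_{bb}\big)^{1/2}.$$
Let $\varrho_a$ be the norms of the columns of $\mathbf B$. Then $\sum_a\varrho_a^3\le\|\mathbf B\|_3^3\le\|\mathbf B\|_2\|\mathbf B\|_4^2\le C\lambda^{1/2}$. This also bounds $\sum_{a,b}|B_{ab}|^3$. Lemma 4.2 yields
$$\mathbb E\big[\mathcal T\,\mathbf 1(t\|R\|\le\lambda^{1/16})\big]\le C\lambda^{3/16}\lambda.$$
Together with Lemma 4.1 for $\xi=t^{1/16}$, this shows that for Gaussian $X$
$$\mathbb P(\mathcal T_i>\Lambda)\le Ct^{1/16}.\tag{4.12}$$

**Comparison.** Let $\phi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
$$\mathfrak F=F(\Phi(B_1),\dots,\Phi(B_k))\prod_i\phi(\mathcal T_i/\Lambda),$$
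extended by zero where a determinant vanishes. In both ensembles, set to zero all entries larger than $\tau=t^{0.49}$ in modulus. Since $t\le n^{-\varepsilon}$, this changes probabilities and the first two moments by less than any power of $1/n$. Note also that $\lambda\le C\sqrt n$ by admissibility.

Adding $s$ to $X_{ab}$ has the effect
$$\Phi\mapsto\Phi+\log|1+sR_{ba}|^2,\qquad R\mapsto R-\frac{s\,R_{\cdot a}R_{b\cdot}}{1+sR_{ba}}.$$
Define
$$\Theta_{ab}=\sum_i\Big(|(R_i)_{ba}|+\Lambda^{-1/3}\|(R_i)_{\cdot a}\|_{\ell^3}\|(R_i)_{b\cdot}\|_{\ell^3}\Big).$$
If all $\mathcal T_i\le3\Lambda$, then $\sum_{a,b}\Theta_{ab}^3\le C\Lambda$ and $\tau\Theta_{ab}\le C\tau\Lambda^{1/3}=o(1)$.

Fix all entries except $X_{ab}$. Suppose that $\mathfrak F$ does not vanish identically on the disk $|X_{ab}|\le\tau$. By the update formulas, all $\mathcal T_i\le3\Lambda$ on this disk, and $\Theta_{ab}$ varies there by a bounded factor. By Hölder's inequality, the derivatives of order $j\le3$ of $\Phi(B_i)$ and $\mathcal T_i/\Lambda$ in $X_{ab}$ are $O(\Theta_{ab}^j)$; the third derivative is understood almost everywhere. The remainder of the second order Taylor expansion of $\mathfrak F$ at $X_{ab}=0$ is thus $O(\|F\|_{C^3}\tau^3\Theta_{ab}^3)$. Here $\Theta_{ab}$ may be evaluated at any point of the disk.

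Let $X^\theta$ take each entry independently from $X$ with probability $\theta$, and from the Gaussian matrix otherwise. Then $\partial_\theta\mathbb E\mathfrak F(X^\theta)$ is the sum over $(a,b)$ of the effect of exchanging the law of that entry. The Taylor polynomials cancel up to the negligible truncation error. Hence
$$|\partial_\theta\mathbb E\mathfrak F(X^\theta)|\le C\|F\|_{C^3}\Big(\tau^3\,\mathbb E\sum_{a,b}\Theta_{ab}^3\mathbf 1(\max_i\mathcal T_i\le3\Lambda)+t\Big)\le C\|F\|_{C^3}t^{0.22}.$$

For $F=1$, this and (4.12) give $\mathbb E\prod_i\phi(\mathcal T_i/\Lambda)\ge1-Ct^{1/16}$ for both ensembles. We can therefore remove the cutoff. ∎

## 5. Path construction

We prove Proposition 3.4.

For part (1), take $F=(\Phi_1-\Phi_2)^2$ and $B_2=B_N(x_0)$. Move $B_1=B_N(x(\tau))$ along a smooth curve in $U$ from $x_0$ to $x$. By (3.2) and Cauchy's estimates, $\|\dot B_1\|_4$ and $\operatorname{Tr}\dot B_1B_j^*$ are bounded. Thus (4.8) gives $|\dot{\mathcal F}|\le C(1+\mathcal F^{1/2})$, with $\mathcal F(0)=0$. The regularized differences are therefore bounded in $L^2$ for each $\xi$. Since $\mathbb E|\Phi_{\xi t}-\Phi|\le C\xi$, part (1) follows.

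For part (2), the same bound allows us to work with $\mathcal F$ at a fixed $\xi$. Consider two sequences, labelled $a=0,1$, with the same limit $(B(\cdot),\sigma,\kappa)$. Denote their matrices at $x_i$, embedded in $\ell^2$, by $B_i^a$, and their inverse variances by $\lambda_a$. Put $B_i=B(x_i)$. It suffices to show that $\mathcal F^0-\mathcal F^1\to0$ as the two sequence indices tend to infinity independently. This gives both the Cauchy property and the uniqueness of the limit.

Add an infinite zero block and multiply all operators on the left by a fixed unitary. We may then assume that $B_1$ is diagonal. Let $\Pi$ be the projection onto the first $M$ coordinates. We write $o_M(1)$ for a quantity whose upper limit along the sequences tends to zero as $M\to\infty$.

By (3.2),
$$\|B_i^a-B_1^a\|_2^2\to\kappa(x_i,x_i)-2\operatorname{Re}\kappa(x_i,x_1)+\kappa(x_1,x_1).$$
Hence these norms are bounded, and $B_i-B_1$ is Hilbert–Schmidt.

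### 5.1. Step 1: Separating the large singular values

Put $C_i^a=\Pi^\perp B_i^a\Pi^\perp$. Connect $B_i^a$ to $\Pi B_i\Pi\oplus C_i^a$ by a straight line, keeping the variance fixed. Its direction $\Delta_i$ has rank at most $2M$ and converges in norm to $-B_i^{\rm off}$, where
$$B_i^{\rm off}=\Pi B_i\Pi^\perp+\Pi^\perp B_i\Pi=(B_i-B_1)^{\rm off}.$$
Since $B_i-B_1$ is Hilbert–Schmidt, $\|B_i^{\rm off}\|_2\to0$ as $M\to\infty$. Thus $\|\Delta_i\|_4=o_M(1)$, and
$$\operatorname{Tr}\Delta_i(B_j^a+\tau\Delta_j)^*\to-(1-\tau)\operatorname{Tr}B_i^{\rm off}(B_j^{\rm off})^*=o_M(1).$$
By (3.1) the path is admissible with a constant independent of large $M$. By (4.8), it changes $\mathcal F$ by $o_M(1)$.

### 5.2. Step 2: Exchanging the small parts

Set $\kappa_{ij}^a=\operatorname{Tr}C_i^a(C_j^a)^*-\lambda_a$ and $\sigma_a=\|C_1^a\|_4^4$. The differences $B_i^a-C_i^a$ have bounded rank, and their norm limits do not depend on $a$. By (T) and (3.2), and because $B_i$ is compact,
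$$\kappa_{ij}^1-\kappa_{ij}^0\to0,\qquad\sigma_1-\sigma_0\to0,\qquad\|C_i^a\|=o_M(1).$$
We also have
$$\operatorname{Tr}C_i^a(C_j^a)^*C_l^a(C_h^a)^*=\sigma_a+o_M(1).\tag{5.1}$$
Indeed, replacing one factor by its counterpart at $x_1$ costs at most $\max_i\|C_i^a-C_1^a\|_2\cdot\max_i\|C_i^a\|\cdot\max_i\|C_i^a\|_4^2$.

Introduce a third block, which does not depend on $i$:
$$C_i^2=C_1^0,\qquad\lambda_2=\|C_1^0\|_2^2.$$
Then $\kappa_{ij}^2=0$ and $\sigma_2=\sigma_0$. With weights
$$p_0=1-\tau,\qquad p_1=\tau,\qquad p_2=\sqrt{2\tau(1-\tau)},$$
define the path
$$\mathcal B_i(\tau)=\Pi B_i\Pi\oplus\bigoplus_{a=0}^2\sqrt{p_a}\,C_i^a,\qquad\lambda(\tau)=\sum_{a=0}^2p_a\lambda_a.$$
It joins the two endpoints of Step 1. The third block makes $\sum_ap_a^2=1$, which keeps the quartic trace essentially constant.

The three terms in (3.1) vary by $o_M(1)$, so the path is admissible. For $0<\tau<1$,
$$\operatorname{Tr}\dot{\mathcal B}_i\mathcal B_j^*-\tfrac12\dot\lambda=\tfrac12(\kappa_{ij}^1-\kappa_{ij}^0).$$
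The products $p_a\dot p_a$ are bounded, so (5.1) gives
$$\operatorname{Tr}\dot{\mathcal B}_i\mathcal B_j^*\mathcal B_l\mathcal B_h^*=\tfrac12\sum_ap_a\dot p_a\sigma_a+o_M(1)=\tfrac\tau2(\sigma_1-\sigma_0)+o_M(1).$$
The error term in (4.9) is at most $C\max\|C_i^a\|^2\max\|C_i^a\|_4^2=o_M(1)$.

Since $\dot t=-t^2\dot\lambda$, by (4.10) the change of variance contributes $-\frac12\dot\lambda\operatorname{Re}\sum c_{ij}$ to the derivative of $\mathcal F$. Altogether,
$$\frac{d\mathcal F}{d\tau}=\operatorname{Re}\sum c_{ij}\big(\operatorname{Tr}\dot{\mathcal B}_i\mathcal B_j^*-\tfrac12\dot\lambda\big)+o_M(1)=o_M(1),$$
uniformly in $\tau$. Hence $\mathcal F^0-\mathcal F^1=o_M(1)$. Letting $M\to\infty$ completes the proof of Proposition 3.4. ∎

## 6. Proof of Theorem 2.5

Divide all matrices by $\sqrt q$. The noise matrices $X'$ and $Y_j'$ then have variance $t=\delta$. Introduce an auxiliary variable $y\in\mathbb C$ and put
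$$A_N(w,y)=B_N^{-1}-\gamma_Nw+yK_N,\qquad B_N(w,y)=A_N(w,y)^{-1}=B_N(1-\gamma_NwB_N+yK_NB_N)^{-1}.$$
The original model corresponds to $y=1$. Define also
$$d_N(w,y)=\det(1-\gamma_NwB_N+yK_NB_N)\exp\Big(\sum_{l\le4}\frac{(\gamma_Nw)^l}l\operatorname{Tr}B_N^l\Big).$$
This differs from the corresponding $\det_5$ by an exponential of traces containing $K_N$. By (T), $d_N$ converges locally uniformly to an entire function $d$ with $d(0,0)=1$. It vanishes exactly where $1-\gamma wB+yKB$ is not invertible. The set
$$U=\{(w,y,\zeta):(w,\zeta)\in\Omega_m,\ d(w,y)\ne0\}$$
is the complement of a proper analytic subset of a convex domain, so it is connected.

**Application of Theorem 3.2.** Consider the $(m+1)N\times(m+1)N$ matrix whose first block column is $(1,\sqrt\delta\zeta_1,\dots,\sqrt\delta\zeta_m)^\top\otimes B_N(w,y)$ and whose other columns vanish. Take a noise matrix with first block row $(X',Y_1',\dots,Y_m')$, completed by independent Gaussian entries. Then
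$$f_N(w,y,\zeta)=\det\Big(1+\Big(X'+\sqrt\delta\sum_j\zeta_jY_j'\Big)B_N(w,y)\Big).$$

The first limit in (3.2) is $B(w,y)\oplus0$, where $B(w,y)=B(1-\gamma wB+yKB)^{-1}$. For the other two, iterate
$$B_N(w,y)=B_N+B_N(\gamma_Nw-yK_N)B_N(w,y).$$
All traces that contain $K_N$, or at least five factors $B_N$, converge by (T). This gives the second limit, with the same $\sigma$. Since $\delta\lambda=1$, it also gives
$$\kappa(x,x')=\kappa_0+gw+\bar g\bar w'+\gamma^2\big(\chi w^2+\nu w\bar w'+\bar\chi\bar w'^2\big)+\sum_j\zeta_j\bar\zeta_j'+\mathcal R(x,x').\tag{6.1}$$
Here $\mathcal R$ is the sum of the limits of those traces, and it depends only on $(B,K,\gamma)$.

If $\sigma>0$ or $\|B\|_2=\infty$, the last assumption of Theorem 3.2 is immediate. Otherwise $B_N\to B$ in $\|\cdot\|_4$ [S, Ch. 2], so $\chi$ and $\nu$ are the corresponding traces of $B$. Comparing (6.1) with the same expansion for $B(w,y)$, we find
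$$\kappa(x,x)-\|B(w,y)\|_2^2=\omega(w)+|\zeta|^2<0.$$

Thus Theorem 3.2 applies with $x_0=(w_0,0,0)$. The entire functions $\widehat{\mathsf P}_N=d_Nf_N$, normalized at $x_0$, therefore converge in law on $U$.

**Extension.** Each point of $\{d=0\}$ in our domain is the center of a small complex disk whose boundary lies in $U$. The same holds for nearby translates of this disk. By Cauchy's formula, the convergence extends to all $(w,\zeta)\in\Omega_m$ and $y\in\mathbb C$. At $y=1$, the function $\widehat{\mathsf P}_N$ is a constant multiple of $\mathsf P_N$.

**Non-vanishing.** It remains to show that the limit is almost surely nonzero at $(w,1,\zeta)$ whenever $(w,\zeta)\in\Omega_m$ and $d(w,0)\ne0$. The limit is universal, so we may take $X$ Gaussian. The total noise $X''$ is then Gaussian with inverse variance $\lambda'=\lambda+O(1)$. Write $A_y=A_N(w,y)$ and
$$\Theta(y)=\log|\det(A_y+X'')|^2-\log|\det(A_0+X'')|^2.$$

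By Proposition 3.4(1), $\mathbb E|\Theta(y)|\le C$ on a circle around $y=1$ that avoids the zeros of $d(w,\cdot)$. Subharmonicity gives $\mathbb E\Theta(1)_+\le C$. For the lower bound,
$$\begin{aligned}\mathbb E\log|\det(A_1+X'')|^2&\ge\log\det(|A_1|^2+1)-\lambda'\\&\ge\log\det(|A_0|^2+1)-\lambda-C\\&\ge\log|\det A_0|^2-C\\&\ge\mathbb E\log|\det(A_0+X'')|^2-C.\end{aligned}$$
The first inequality is (4.4), started at variance zero with $\eta=1$. The second holds because $K_N$ has bounded rank and norm. The third follows from $\log(1+b^2)\ge b^2-b^4/2$ and (3.2). The last is Proposition 3.3.

Thus $\mathbb E|\Theta(1)|\le C$. The limit at $(w,0,\zeta)$ is almost surely nonzero by Proposition 3.4(1), and hence so is the limit at $(w,1,\zeta)$. In particular we may normalize at $(w_0,1,0)$. This proves Theorem 2.5. ∎

*Proof of Corollary 2.6.* Parts (1) and (2) follow from Hurwitz's theorem. For the time $\tau_j$ take $\zeta=(\sqrt{\tau_1},\sqrt{\tau_2-\tau_1},\dots,\sqrt{\tau_j-\tau_{j-1}},0,\dots,0)$.

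For (3), put $g_j(w)=\partial_{\zeta_j}\Xi_N(w,0)$. Given $X$, these are independent centered Gaussian analytic functions with covariance $H_N$. On a compact set,
$$\mathbb P\big(\sup|g_1|^2\ge\sup H_N(w,w)\,\big|\,X\big)\ge e^{-1}.$$
Since $g_1$ is tight, so is $H_N$. The average $m^{-1}\sum_{j\le m}g_j(w)\overline{g_j(w')}$ has conditional mean $H_N(w,w')$ and conditional variance $H_N(w,w)H_N(w',w')/m$. For each $m$ it converges in law, jointly with $\Xi_N$. Letting $m\to\infty$ proves the claim. ∎

*Proof of Theorem 2.7.* Take $X$ Gaussian and $w\in\Omega$ with $d(w,0)\ne0$. Apply (3.3) to $B_N(w,0)$. The large singular values converge. By the Lindeberg central limit theorem, the small ones contribute $-\sigma u+\sqrt\sigma\mathcal N$. The second moments are bounded, so the integrand converges to $\mathbb E(S_{w,u})_+$. It is dominated by (4.6), and hence $\mathbb E\Phi\to\mathfrak f(w)$.

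By Proposition 3.4(1),
$$\mathbb E\log|\Xi(w,0)|^2=\mathfrak f(w)+\log|d(w,0)|^2+\text{const}.$$
The function $\mathbb E\log_+|\Xi(\cdot,0)|$ is locally bounded by subharmonicity, and $\mathfrak f\ge0$. Fubini's theorem therefore allows us to take the distributional Laplacian. Finally, $d(w,0)=\det_5(1-\gamma wB)$. ∎

## Appendix A. Proofs of the auxiliary statements

*Proof of Lemma 2.3.* Let $s_j$ be the singular values of $A$. Replace them by $\max\{s_j,\sqrt q\}$ and call the result $\sqrt q\,B_N^{-1}$. Then $B_N$ has squared singular values $b_j^2=\min\{1,q/s_j^2\}$, and
$$b_j^2/2\le q/(s_j^2+q)\le b_j^2.$$
Hence $\mathfrak n(q)\le\|B_N\|_4^4\le4\mathfrak n(q)$, $\operatorname{rank}K_N\le4\mathfrak n(q)$ and $\|K_N\|\le1$.

Next, $\operatorname{Tr}B_NB_N^*-Nq=\sum_j\varphi_j$, where $\varphi_j=b_j^2-q/(s_j^2+v^2)$. If $q>v^2$, then $\mathfrak n(q)=1/4$, which forces $s_j^2\ge q$ for all $j$. In both cases, $q>v^2$ and $q=v^2$, we get
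$$0\le\varphi_j\le\min\{b_j^4,b_j^2/2\}.$$
This proves the first claim.

If $\sigma=0$, the tails of $\sum_jb_j^4$ are uniformly small, so $\kappa_0\le\|B\|_2^2/2$. Also $\|B\|_4^4\ge1/4$, and hence $\omega(0)<0$. ∎

*Proof of Proposition 2.8.* By Theorem 2.7 and Jensen's formula,
$$\int_0^R\frac{n(\varrho)}\varrho\,d\varrho=\frac12\Big(\operatorname*{avg}_{|w|=R}\mathfrak f-\mathfrak f(0)\Big)+\sum_{|\alpha_j|<\gamma R}\log\frac{\gamma R}{|\alpha_j|},$$
where the sum is absent in case (1). Since $n$ is monotone, it suffices to find the order of the right side.

In case (1), $\mathfrak f$ is a function of $\kappa(w)$. It is bounded where $\kappa\le0$, and asymptotic to $\kappa^2/(2\sigma)$ as $\kappa\to\infty$. The polynomial (2.4) has degree $0$, $1$ or $2$. Because $\nu\ge0$, a nonconstant leading part is positive in some sector. The three degrees give the three alternatives.

In case (2), $\|B\|_2=\infty$, so $\Omega=\mathbb C$. The sum above is of order $R^s$, and $\mathfrak f\ge0$. It remains to prove that the average of $\mathfrak f$ is $O(R^s)$. Write $z=\gamma w$ and, after rescaling, let $|z|=R$. Then
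$$S_{w,u}=\kappa_0+\sum_j\Big(\frac{\mathcal E_j}{|\alpha_j-z|^2+u}-\frac1{|\alpha_j|^2}\Big).$$

Let $u_0=M^2R^2$. For a large fixed $M$ and all large $R$,
$$\mathbb ES_{w,u_0}\le\kappa_0-\frac12\sum_{|\alpha_j|\le MR}|\alpha_j|^{-2}+CR\sum_j(|\alpha_j|+MR)^{-3}\le\kappa_0-c(MR)^{s-2}+CR(MR)^{s-3}\le-1.$$
The mean of $S_{w,u}$ decreases in $u$. For $u>u_0$ we therefore have
$$\mathbb Ee^{(u-u_0)S_{w,u}}=\exp\int_{u_0}^u\mathbb ES_{w,u'}\,du'\le e^{-(u-u_0)}.$$
Hence the range $u\ge u_0+1$ contributes at most $1$ to $\mathfrak f$.

For smaller $u$, consider the terms with $|\alpha_j|>2R$. Their sum has mean at most $CR^{s-2}$ and bounded variance. Consequently,
$$\mathfrak f(w)\le CR^s+\sum_{|\alpha_j|\le2R}\log\Big(1+\frac{u_0+1}{|\alpha_j-z|^2}\Big).$$
Each logarithm has a bounded average over $|z|=R$, and there are $O(R^s)$ of them. ∎

*Proof of Corollary 2.9.* Let $a_j$ be the entries of $A$. Take $q=N^{-2/(p+2)}$, $K_N=0$ and $B_N=\sqrt qA^{-1}$, so that $Nq=N^{p/(p+2)}$. The points $a_j/\sqrt q$ converge in law to the Poisson process $(\alpha_j)$.

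The variable $|a_1|^{-2}$ has mean one and tail index $(p+2)/2\in(1,2)$. The variables $|a_1|^{-3}$ and $|a_1|^{-4}$ have tail indices below one. By the point process form of the stable limit theorem [R, Ch. 7], $q\sum_j(|a_j|^{-2}-1)$ converges, jointly with the points, to the compensated sum of the $|\alpha_j|^{-2}$. The cubic and quartic traces converge to the corresponding absolutely convergent sums.

The edge data thus converge in law, with $B=\operatorname{diag}(1/\alpha_j)$, $\sigma=0$, $\gamma>0$ and $g=\gamma\operatorname{Tr}B^2B^*$. Almost surely $\#\{j:|\alpha_j|\le R\}\asymp R^{p+2}$. Apply Corollary 2.6 conditionally on $A$, and use the extended continuous mapping theorem. ∎

## References

[AEK] O. Ajanki, L. Erdős, T. Krüger, *Singularities of solutions to quadratic vector equations on the complex upper half-plane*, Comm. Pure Appl. Math. 70 (2017).

[AK] J. Alt, T. Krüger, *Brown measures of deformed $L^\infty$-valued circular elements*, arXiv:2409.15405.

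[BCG] C. Bordenave, D. Chafaï, D. García-Zelada, *Convergence of the spectral radius of a random matrix through its characteristic polynomial*, Probab. Theory Related Fields 182 (2022).

[BGNTW] Z. Burda, J. Grela, M. Nowak, W. Tarnowski, P. Warchoł, *Dysonian dynamics of the Ginibre ensemble*, Phys. Rev. Lett. 113 (2014).

[CCEJ] A. Campbell, G. Cipolloni, L. Erdős, H. C. Ji, *On the spectral edge of non-Hermitian random matrices*, arXiv:2404.17512.

[CEJ] G. Cipolloni, L. Erdős, H. C. Ji, *Non-Hermitian spectral universality at critical points*, arXiv:2409.17030.

[CES] G. Cipolloni, L. Erdős, D. Schröder, *Edge universality for non-Hermitian random matrices*, arXiv:1908.00969.

[CP] M. Camarri, J. Pitman, *Limit distributions and random trees derived from the birthday problem with unequal probabilities*, Electron. J. Probab. 5 (2000).

[DF] P. Desrosiers, P. Forrester, *A note on biorthogonal ensembles*, J. Approx. Theory 152 (2008).

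[DHK] B. Driver, B. Hall, T. Kemp, *The Brown measure of the free multiplicative Brownian motion*, Probab. Theory Related Fields 184 (2022).

[EJ] L. Erdős, H. C. Ji, *Density of Brown measure of free circular Brownian motion*, arXiv:2307.08626.

[F] Y. Fyodorov, *Kac–Rice inspired approach to non-Hermitian random matrices*, arXiv:2506.21058.

[FL] P. Forrester, D.-Z. Liu, *Singular values for products of complex Ginibre matrices with a source: hard edge limit and phase transition*, arXiv:1503.07955.

[HP] S. Hikami, R. Pnini, *Density of state in a complex random matrix theory with external source*, J. Phys. A 31 (1998).

[K] S. Karlin, *Total Positivity*, Stanford University Press, 1968.

[KO] W. König, N. O'Connell, *Eigenvalues of the Laguerre process as non-colliding squared Bessel processes*, Electron. Commun. Probab. 6 (2001).

[KY] A. Knowles, J. Yin, *Anisotropic local laws for random matrices*, Probab. Theory Related Fields 169 (2017).

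[LS1] J. O. Lee, K. Schnelli, *Edge universality for deformed Wigner matrices*, Rev. Math. Phys. 27 (2015).

[LS2] J. O. Lee, K. Schnelli, *Extremal eigenvalues and eigenvectors of deformed Wigner matrices*, Probab. Theory Related Fields 164 (2016).

[LZ1] D.-Z. Liu, L. Zhang, *Critical edge statistics for deformed GinUEs*, arXiv:2311.13227.

[LZ2] D.-Z. Liu, L. Zhang, *Phase transition of eigenvalues in deformed Ginibre ensembles*, arXiv:2204.13171.

[LZ3] D.-Z. Liu, L. Zhang, *Repeated erfc statistics for deformed GinUEs*, arXiv:2402.14362.

[MO] A. Maltsev, M. Osman, *Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries*, preprint (2023).

[O] M. Osman, *Universality for diagonal eigenvector overlaps of non-Hermitian random matrices*, preprint (2024).

[OV] G. Olshanski, A. Vershik, *Ergodic unitarily invariant measures on the space of infinite Hermitian matrices*, Amer. Math. Soc. Transl. Ser. 2, 175 (1996).

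[R] S. Resnick, *Heavy-Tail Phenomena*, Springer, 2007.

[S] B. Simon, *Trace Ideals and Their Applications*, 2nd ed., Amer. Math. Soc., 2005.

[Z] L. Zhang, *Mean eigenvector self-overlap in deformed complex Ginibre ensemble*, arXiv:2407.09163.

[Zh] P. Zhong, *Brown measure of the sum of an elliptic operator and a free random variable in a finite von Neumann algebra*, preprint (2021).
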